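\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\QA}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\II}{\mathcal I}
\newcommand{\Ar}{\mathcal A}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dimH}{\dim_{\mathcal H}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\title{ON THE SARD CONJECTURE FOR ANALYTIC AND QUASIANALYTIC CURVES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Sard conjecture of sub-Riemannian geometry says that the singular
curves issuing from a point reach only a null set. Lerario, Rizzi and
Tiberio recently disproved it in this generality. Earlier they had proved
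it in Carnot groups for curves whose controls are piecewise analytic with a
sufficiently large radius of convergence.

We prove the conjecture for \emph{all} piecewise analytic singular curves of
\emph{every} analytic bracket-generating distribution, and more generally
for all piecewise quasianalytic ones. We also find the best possible bound on
the dimension. The endpoints of these curves form a set of Hausdorff
codimension at least two, and at least three for a left-invariant
distribution on a Lie group.

The proof carries over to spaces of curves the scheme of Ferone, Korobkov and
Roviello, in which Taylor approximation on small cubes is combined with
Yomdin's bounds for polynomials. Here the cubes parametrize solutions of
differential equations with a singular point, and they are chosen anew at
each scale.

\medskip
\noindent{\bf MSC 2020:} 53C17 (58K05, 14P10, 26E10)

\noindent{\bf Key words:} {\it Sard conjecture, endpoint map, singular
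curves, quasianalytic classes, near-critical values}
\end{abstract}

\section{Introduction}

By the Morse--Sard theorem, the critical values of a $C^\infty$ mapping
between finite-dimensional manifolds form a null set. Dubovitski\u{\i} and
Federer sharpened this: the set where the rank is at most $m$ has an image of
Hausdorff dimension at most $m$ (see \cite{FKR} for the history and for a
very general version). In infinite dimensions both statements fail, even for
cubic polynomials \cite{Kup}. This paper concerns the infinite-dimensional
mapping that underlies sub-Riemannian geometry.

Let $M$ be a real-analytic manifold of dimension $n$. Let $X_1,\dots,X_k$ be
analytic vector fields on $M$ which are \emph{bracket generating}, i.e.,
together with their iterated brackets they span every tangent space. Fix
$x_0\in M$. A \emph{control} $u\in L^2([0,1],\R^k)$ determines a curve by
$$
\dot\gamma_u=\sum_{i=1}^k u_i(t)X_i(\gamma_u),\qquad \gamma_u(0)=x_0 .
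$$
The \emph{endpoint map} $E(u)=\gamma_u(1)$ is smooth on the open set where it
is defined. Put
$$
Z_m=\{u:\ \rank d_uE\le m\}.
$$
The controls in $Z_{n-1}$, and their curves, are called \emph{singular}. The
Sard conjecture of Zhitomirskii and Montgomery, which was posed for smooth
vector fields, states that $E(Z_{n-1})$ has measure zero; see
\cite[\S10.2]{Mon} and \cite[Problem~III]{Agr}. In the lowest dimension more
is true.

\medskip\noindent
{\bf Theorem A (Belotto da Silva, Figalli, Parusi\'nski, Rifford
\cite{BFPR}).} {\sl For an analytic bracket-generating distribution of rank
two on a three-dimensional manifold, $\dimH E(Z_2)\le1$.}
\medskip

In higher dimensions the conjecture was confirmed for Carnot groups of step
two and for several other classes of groups \cite{LMOPV,BV,BNV,LLNPR}. For
analytic distributions it was confirmed for curves of minimal rank, under an
additional hypothesis on the characteristic foliation \cite{BPR2}. In 2026,
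however, Lerario, Rizzi and Tiberio \cite{LRT2} found a smooth distribution
on $\R^4$ whose endpoint map has no regular values, and Wang and Zelenko
\cite{WZ} found an equiregular one. The question is therefore for which
singular curves the conjecture is true. The strongest result known to us
that restricts the curves, and not the rank or the step, is the following.

\medskip\noindent
{\bf Theorem B (Lerario, Rizzi, Tiberio \cite{LRT1}).} {\sl Let $M$ be a
Carnot group, and divide $[0,1]$ into $\ell$ equal intervals. There is
$r=r(M,\ell)>1$ such that the singular controls which are analytic on each
interval, with radius of convergence greater than $r$, have their endpoints
in a null set. For controls which are entire on each interval, this set has
Hausdorff dimension at most $n-1$.}
\medskip

The proof of Theorem~B uses both restrictions. In a Carnot group $E$ is a
polynomial, and a large radius of convergence gives finite-dimensional
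approximations with a large exponential rate. It is shown in \cite{LRT1} that
for general polynomials a smaller exponential rate does not suffice. This
leaves the following problem, even in Carnot groups.

\medskip\noindent
{\bf Problem C.} {\sl Does the Sard conjecture hold when both the
distribution and the curves are analytic?}
\medskip

We show that it does, for a much larger class of curves, and with the
optimal bound on the dimension.

\subsection{The Sard theorem for analytic distributions}

We call $u\in C^\infty([a,b],\R^k)$ \emph{quasianalytic} if
\begin{equation}\label{qa}
|u^{(j)}(t)|\le C^{j+1}j!\,\mu_j\qquad(t\in[a,b],\ j\ge0)
\end{equation}
for some constant $C$ and some logarithmically convex sequence
$1=\mu_0\le\mu_1\le\dots$ with
$\sum_j\mu_j/((j+1)\mu_{j+1})=\infty$. The choice $\mu_j\equiv1$ gives the
analytic functions. Denote by $\QA$ the set of controls that are
quasianalytic on each closed interval of some finite partition of $[0,1]$.
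Jumps at the points of the partition are allowed. The partition and the
sequences $(\mu_j)$ may depend on the control.

\begin{thm}\label{T1}{\sl
Let $X_1,\dots,X_k$ be analytic bracket-generating vector fields on $M$, let
$x_0\in M$, and let $1\le m\le n-1$. Then
$$
\dimH E(Z_m\cap\QA)\le m-1 .
$$
In particular, the singular curves from $x_0$ with piecewise analytic or
piecewise quasianalytic controls reach a set of dimension at most $n-2$.}
\end{thm}

\begin{rem}
The bound $n-2$ is attained for every $n\ge3$. Take the Martinet fields
$\partial_1$, $\partial_2+x_1^2\partial_3$ on $\R^n$ together with
$\partial_4,\dots,\partial_n$. Every segment from the origin in the subspace
$\{x_1=x_3=0\}$ is singular.
\end{rem}

In complex geometry all curves are analytic, so there the conjecture holds
without restriction. Let $X_1,\dots,X_k$ be holomorphic bracket-generating
fields on a complex manifold. A holomorphic disc $\gamma$ with
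$\gamma'=\sum u_iX_i(\gamma)$ and holomorphic $u_i$ is called singular if the
adjoint of the linearized equation has a nonzero holomorphic solution that
annihilates all the $X_i$.

\begin{cor}{\sl
The singular holomorphic discs centred at a given point cover a null set.}
\end{cor}

Indeed, each radial segment of such a disc is a singular curve, with analytic
control, for the real fields underlying $X_i$ and $\sqrt{-1}\,X_i$.

\subsection{The Sard theorem for Lie groups}

On a group one more dimension is gained. Nilpotency is not needed.

\begin{thm}\label{T2}{\sl
Let $M$ be a Lie group, let $X_1,\dots,X_k$ be left-invariant
bracket-generating vector fields, and let $2\le m\le n-1$. Then
$$
\dimH E(Z_m\cap\QA)\le m-2 .
$$
In particular, the singular curves from $x_0$ with controls in $\QA$ reach a
set of dimension at most $n-3$.}
\end{thm}

\begin{rem}
The bound $n-3$ is attained in the product of the Heisenberg group with
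$\R^{n-3}$. Codimension three had been obtained for free groups of step two
in \cite{LMOPV} and for all Carnot groups of step two in \cite{BNV}. For a
general Carnot group, Theorem~\ref{T2} improves Theorem~B by two dimensions
even for entire controls.
\end{rem}

In a Carnot group of step three, every length minimizer from the identity is
a normal geodesic of some Carnot subgroup \cite{TY,LMOPV}, so it has an
analytic control. In \cite{LMOPV} this was used to show that the endpoints of
singular minimizers have codimension at least one. Theorem~\ref{T2} gives
more.

\begin{cor}{\sl
In a sub-Riemannian Carnot group of step three, the endpoints of all singular
length minimizers from the identity form a set of codimension at least
three.}
\end{cor}

\begin{rem}
Quasianalyticity is used only to exclude contact of infinite order with
analytic sets (Lemma~\ref{L-flat}). No rate of approximation of the controls
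is used. Theorems~\ref{T1} and~\ref{T2} make no assertion about arbitrary
$L^2$ controls, and they do not settle the Sard conjecture for all length
minimizers.
\end{rem}

We now describe the method and its sources. In \cite{FKR}, which builds on
\cite{BKK}, a mapping is replaced on each small cube by a polynomial. Its
critical points become near-critical points of that polynomial, Yomdin's
bound \cite{Y1} counts their images, and the results are summed over the
cubes. This scheme does not require the critical points to lie on one
finite-dimensional manifold. It is enough that, at each precision $\delta$,
they lie near $\delta^{-\eta}$ smooth images of a cube, with $\eta$ small.
Notions of this kind go back to Yomdin \cite{Y3} and are the basis of
\cite{LRT1}.

The class $\QA$ is far too large to be approximated in this way, so our task
is to produce the cubes. First we replace a singular curve by a chain of
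solutions of differential equations that depend on finitely many parameters
and may be singular at one end. The characteristic foliations used here come
from \cite{BPR1,BPR2}; see also \cite{Sus}. The flow of such an equation may
distort distances exponentially, but a suitable boundary value problem on
$[\e,1]$ loses only a fixed power of $\e$. Extrapolation to $[0,\e]$ gains
an arbitrarily high power, and this makes $\eta$ small.

Section~2 collects the tools. Section~3 proves the theorems, apart from the
construction of the cubes, which is carried out in the Appendix.

\section{Preliminaries}

We write $I^D=[0,1]^D$. The norm $\|v\|_{C^K}$ is the largest of the suprema
of the derivatives of $v$ of orders $0,\dots,K$. The singular values of a
linear map are denoted by $\lambda_1\ge\lambda_2\ge\dots$. The letter $C$
denotes constants that may change from line to line and never depend on the
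small parameters $\delta,\e,\rho$.

We use Landau's inequality: if $\|G\|_{C^2(I^D)}\le C_0$ and
$|G|\le C_0\delta$ with $\delta\le1$, then $|dG|\le C\delta^{1/2}$. It
follows from Taylor's formula on segments of length $\delta^{1/2}/2$.

\subsection{On lifts of singular curves}

Fix $m\le n-1$. Let $N$ be the analytic manifold of tuples
$z=(x,p_1,\dots,p_{n-m})$, where $x\in M$ and the covectors $p_j\in T_x^*M$
are linearly independent. Put $\nu=\dim N$ and $\pi(z)=x$. On $N$ we have the
$1$-forms and the functions
$$
\vt_j=p_j\,dx,\qquad h_{ij}=p_j(X_i(x)).
$$
We write $\vt=(\vt_j)$ and $h=(h_{ij})$. The flow of $X_i$ acts on covectors,
and this defines an analytic field $Y_i$ on $N$ whose flow preserves $\vt$.
By Cartan's formula,
\begin{equation}\label{cartan}
\vt_j(Y_i)=h_{ij},\qquad d\vt_j(Y_i,\cdot)=-dh_{ij}.
\end{equation}
The image of $d_uE$ is spanned by the vectors $X_i(\gamma_u(t))$ transported
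to $\gamma_u(1)$ by the flow of the control \cite[Chapter~5]{Mon}. Hence
$u\in Z_m$ if and only if there is a curve $\psi:[0,1]\to N$ with
$\pi(\psi(0))=x_0$ and
\begin{equation}\label{lift}
\dot\psi=\sum_i u_i(t)Y_i(\psi),\qquad h(\psi(t))\equiv0 .
\end{equation}
We call $\psi$ a \emph{lift} of $u$. Note that $\pi(\psi(1))=E(u)$.

We fix proper smooth embeddings of $M$ and $N$ into Euclidean spaces and use
them to measure distances and $C^K$ norms. On compact parts of a coordinate
chart we may use the coordinates instead.

\subsection{On quasianalytic controls}

A $C^\infty$ curve $\psi:[a,b]\to N$ is \emph{nowhere flat} if the following
holds for every $t_0\in[a,b]$ and every function $f$ analytic near
$\psi(t_0)$: if the Taylor series of $f\circ\psi$ at $t_0$ is zero, then
$f\circ\psi$ vanishes near $t_0$. The next fact is a form of the known
stability of Denjoy--Carleman classes under solving differential equations.

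\begin{lem}\label{L-flat}{\sl
If $u$ is quasianalytic on $[a,b]$, then every solution of
$\dot\psi=\sum u_iY_i(\psi)$ on $[a,b]$ is nowhere flat.}
\end{lem}

\begin{proof}
Extend $f$ and the $Y_i$ to bounded holomorphic maps on a complex ball about
$\psi(t_0)$. Let $t$ be close to $t_0$, let $j\ge1$, and let $\tilde u$ be
the Taylor polynomial of $u$ at $t$ of degree $j$. Logarithmic convexity
gives $\mu_i\le\mu_j^{i/j}$ for $i\le j$. By \eqref{qa}, $|\tilde u|\le2C$ on
the complex disc about $t$ of radius $c\mu_j^{-1/j}\le c$, provided
$c\le1/(2C)$.

If $c$ is small, independently of $t$ and $j$, then the holomorphic solution
with control $\tilde u$ and value $\psi(t)$ at $t$ exists on this disc and
stays in the ball. It has the same $j$-jet at $t$ as $\psi$. Cauchy's
inequality gives $|(f\circ\psi)^{(j)}(t)|\le C'c^{-j}j!\,\mu_j$. Thus
$f\circ\psi$ is quasianalytic near $t_0$. By the Denjoy--Carleman theorem
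\cite[Theorem~1.3.8]{Hor}, a quasianalytic function on an interval whose
Taylor series at one point is zero vanishes identically.
\end{proof}

\subsection{On Yomdin's estimates and polynomial approximation}

We need two facts about polynomials. In both, the constant does not depend on
the coefficients.

\begin{thm}[\cite{Y1}; see also \cite{FKR}]\label{T-Y}{\sl
Let $P:\R^D\to\R^n$ be a polynomial of degree at most $K$, let $Q$ be a cube
of side $r$, let $0\le j<\min(D,n)$, and let $0<\e\le1$. Then the image under
$P$ of the set
$$
\{\theta\in Q:\ \lambda_1(d_\theta P)\le1,\ \lambda_{j+1}(d_\theta P)\le\e\}
$$
is covered by at most $C(D,n,K)\,\e^{-j}$ balls of radius $\e r$.}
\end{thm}

\begin{thm}[Yomdin--Gromov \cite{Y2,Gro}; see \cite{Bur}]\label{T-YG}{\sl
Let $Q\subset I^D$ be a closed cube and $P$ a real polynomial of degree at
most $d$. For every $K$, the set $Q\cap\{P\le0\}$ is the union of the images
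of at most $C(D,d,K)$ maps $\phi:I^D\to I^D$ with
$\|\phi\|_{C^K}\le C(D,K)$.}
\end{thm}

(The usual statement has open cubes of dimension at most $D$ as domains.
Apply it with $K+1$ derivatives, extend by continuity, and add dummy
variables.)

We transfer these facts to smooth maps by the cube-by-cube argument of
\cite{FKR}. In the next two lemmas $K\ge2$, and $C$ depends only on $C_0$,
$K$ and the dimensions.

\begin{lem}\label{L-ent}{\sl
Let $v:I^D\to\R^n$ satisfy $\|v\|_{C^K}\le C_0$ and
$\lambda_{j+1}(dv)\le C_0\e$ on $I^D$, where $0\le j<\min(D,n)$ and
$0<\e\le1$. Then $v(I^D)$ is covered by at most $C\e^{-j-D/(K-1)}$ balls of
radius $C\e$.}
\end{lem}

\begin{proof}
Divide $I^D$ into at most $C\e^{-D/(K-1)}$ cubes $Q$ of side at most
$\e^{1/(K-1)}$. On $Q$, a Taylor polynomial $P$ of $v$ of degree $K-1$
satisfies $|v-P|+|dv-dP|\le C\e$. Hence $\lambda_1(dP)\le C_1$ and
$\lambda_{j+1}(dP)\le C_1\e$ on $Q$. Apply Theorem~\ref{T-Y} to $P/C_1$ and
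sum over the cubes.
\end{proof}

\begin{lem}\label{L-cut}{\sl
Let $G:I^D\to\R^l$ satisfy $\|G\|_{C^K}\le C_0$, and let $0<\delta\le1$. Then
the set $\{|G|\le C_0\delta\}$ is covered by the images of at most
$C\delta^{-D/K}$ maps $\phi:I^D\to I^D$ such that
$$
\|\phi\|_{C^K}\le C,\qquad |G\circ\phi|\le C\delta,\qquad
|d(G\circ\phi)|\le C\delta^{1/2}\quad\mbox{on }I^D .
$$}
\end{lem}

\begin{proof}
Divide $I^D$ into at most $C\delta^{-D/K}$ cubes $Q$ of side at most
$\delta^{1/K}$. On $Q$ we have $|G-P|\le C_1\delta$ for a Taylor polynomial
$P$ of degree $K-1$. Apply Theorem~\ref{T-YG} to
$Q\cap\{|P|^2\le(C_0+C_1)^2\delta^2\}$. This set contains
$Q\cap\{|G|\le C_0\delta\}$, and $|G|\le C\delta$ on it. The last estimate is
Landau's inequality for $G\circ\phi$.
\end{proof}

\subsection{On linear systems with a singular point}

We use the formal classification of linear differential systems.

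\begin{thm}[Hukuhara--Turrittin; see {\cite[Theorem~3.1]{PS}}]\label{T-HT}
{\sl Let $\hat A$ be a square matrix over the field $\mathbb C((t))$ of
formal Laurent series. There are $q\in\N$ and an invertible matrix $\hat P$
over $\mathbb C((s))$ such that the substitution $t=s^q$, $w=\hat Py$ splits
the system $dw/dt=\hat Aw$ into blocks
$$
dy/ds=\bigl(Q'(s)+\Lambda/s\bigr)y,
$$
where $Q$ is a scalar polynomial in $1/s$ and $\Lambda$ is a constant
matrix.}
\end{thm}

The following consequence is close to Malgrange's theorem on solvability in
flat functions \cite{Mal}.

\begin{lem}\label{L-lin}{\sl
Let $A(t)$ be a real $\nu\times\nu$ matrix such that $t^aA(t)$ is $C^\infty$
on $[0,1]$ for some integer $a$. Then there is $b$ with the following
property. For every $\e\in(0,\frac12)$, the operator $Lw=\dot w-Aw$ has a
linear right inverse $R:C([\e,1],\R^\nu)\to C^1([\e,1],\R^\nu)$ with
\begin{equation}\label{rinv}
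\sup|R\chi|\le\e^{-b}\sup|\chi| .
\end{equation}}
\end{lem}

\begin{proof}
It suffices to treat $[\e,t_0]$ for a fixed small $t_0$, since on $[t_0,1]$
we can solve an initial value problem. We may also work with complex
functions and take real parts at the end.

Apply Theorem~\ref{T-HT} to the Laurent series of $A$. By Borel's theorem,
$\hat P$ is the Laurent series of a matrix $P(s)$ which is a power of $s$
times a smooth matrix. The series of $\det P$ is not zero, so $P^{-1}$ has
the same form on some interval $(0,s_0]$ with $s_0<1$. The substitution
$t=s^q$, $w=Py$ changes our estimates only by fixed powers of $\e$. It leads
to the equation
$$
y'=(A_0+A_1)y+\chi\qquad\mbox{on }[\e^{1/q},s_0],
$$
where $A_0$ is the block matrix of Theorem~\ref{T-HT} and $A_1(s)=O(s^j)$ for
all $j$.

Decrease $s_0$ so that each $\operatorname{Re}Q$ is monotone on $(0,s_0]$.
On each block put
$$
R_0\chi(s)=\int_{s_*}^s e^{Q(s)-Q(\sigma)}(s/\sigma)^{\Lambda}
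\chi(\sigma)\,d\sigma ,
$$
where $s_*=\e^{1/q}$ if $\operatorname{Re}Q$ is nonincreasing, and $s_*=s_0$
otherwise. This is a right inverse of $d/ds-A_0$. By the choice of $s_*$, the
exponential has modulus at most $1$. So the kernel is bounded by
$(s\sigma)^{-\beta}$, where $\beta$ is the largest of the norms
$\|\Lambda\|$.

In the norm $\sup s^\beta|y(s)|$, the operator $y\mapsto R_0(A_1y)$ therefore
has norm at most $C\int_0^{s_0}\sigma^{-2\beta}|A_1|\,d\sigma$. This is less
than $\frac12$ if $s_0$ is small. Hence the equation $y=R_0(A_1y+\chi)$ has a
unique solution. It is linear in $\chi$ and satisfies
$\sup|y|\le C\e^{-2\beta/q}\sup|\chi|$. Since $\e<\frac12$, the constants can
be absorbed by increasing $b$.
\end{proof}

\section{Proofs of the main results}

\subsection{Reduction to model arcs}\label{S-red}

Cover $M$ by countably many analytic charts. Over each of them the
coordinates $(x,p)$ identify $N$ with an open set $U\subset\R^\nu$. Let
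$\RR_U$ be the smallest $\mathbb Q$-algebra of functions on $U$ which
contains $1$, the coordinates and the $h_{ij}$, and is closed under partial
differentiation. It is countable and consists of analytic functions.

If $S\subset U$ is a submanifold, a vector $w\in T_zS$ is
\emph{characteristic} for $S$ if $\vt(w)=0$ and $d\vt(w,w')=0$ for all
$w'\in T_zS$. A \emph{model} is a tuple $(U,f,g,W_1,\dots,W_r,S)$ with the
following properties.
\begin{itemize}
\item[(a)] The components of $f=(f_1,\dots,f_l)$, the function $g$, and the
coefficients of the vector fields $W_i$ belong to $\RR_U$.
\item[(b)] The function $g$ is divisible in $\RR_U$ by an $l\times l$ minor
of $df$, and $W_if=0$ on all of $U$.
\item[(c)] $S$ is a connected component of the manifold $\{f=0,\ g\ne0\}$,
and the $W_i$ are characteristic for $S$ at all its points.
\end{itemize}
A minor of order zero is understood to be $1$. There are only countably many
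models.

A \emph{model arc} is a $C^\infty$ curve $z:[0,1]\to U$ such that, for some
model, $z(t)\in S$ for $t>0$, the Taylor series of $g\circ z$ at $0$ is not
zero, and
\begin{equation}\label{arc}
g(z)\,\dot z=\sum_{i=1}^r P_i(t)\,W_i(z)
\end{equation}
with some real polynomials $P_i$. Let $\Gamma\subset N\times N$ be the set of
all pairs $(z(0),z(1))$ and $(z(1),z(0))$, where $z$ is a model arc. The
projection of a model arc to $M$ need not be tangent to the span of the
$X_i$; only its relation to $\vt$ will matter.

\begin{lem}\label{L-red}{\sl
Let $\psi$ be a lift of a control $u\in Z_m\cap\QA$. Then there are points
$z_0=\psi(0),z_1,\dots,z_\ell=\psi(1)$ with $(z_{i-1},z_i)\in\Gamma$ for all
$i$.}
\end{lem}

\begin{proof}
Being joined by such a finite sequence is an equivalence relation. Since
$[0,1]$ is connected, it suffices to show that the class of $\psi(t)$ is
constant on a one-sided neighbourhood of each point, on either side. We
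shift and possibly reverse the time. By Lemma~\ref{L-flat} we may then assume
that $\psi:[0,t_0]\to U$ is a nowhere flat solution of \eqref{lift}. We will
join $\psi(0)$ to $\psi(t_1)$ by two model arcs for every small $t_1>0$.

\medskip
{\sc Step I: a manifold containing the curve.}
Let $\II$ be the set of $\varphi\in\RR_U$ that vanish on $\psi([0,t_0])$. For
$\varphi\in\RR_U$, the set of times at which $\varphi\circ\psi$ has zero
Taylor series is both open and closed. So if $\varphi\notin\II$, then
$\varphi\circ\psi$ has finite order at $0$. In particular, decreasing $t_0$
does not change $\II$.

Choose $f_1,\dots,f_l\in\II$, with $l$ as large as possible, such that some
$l\times l$ minor $g_1$ of $df$ is not in $\II$. Decrease $t_0$ so that
$g_1\circ\psi\ne0$ on $(0,t_0]$. Let $S_1$ be the component of the analytic
manifold $\{f=0,\ g_1\ne0\}$ that contains $\psi((0,t_0])$. Denote by
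$y_1,\dots,y_{\nu-l}$ the coordinates whose columns are not used in $g_1$.
Cramer's rule gives fields $V_1,\dots,V_{\nu-l}$ with coefficients in $\RR_U$
such that
$$
V_if=0,\qquad V_iy_j=g_1\delta_{ij}\qquad\mbox{on }U,
$$
and such that $V_i\varphi$ is, up to sign, a minor of order $l+1$ of
$d(f,\varphi)$.

By the maximality of $l$, we have $V_i\II\subset\II$. The $V_i$ form a frame
on $S_1$. Thus for $\varphi\in\II$ all derivatives of $\varphi|_{S_1}$ vanish
at $\psi(t_0)$, and by analyticity
\begin{equation}\label{ideal}
\varphi|_{S_1}=0\qquad\mbox{for all }\varphi\in\II .
\end{equation}
In particular $h=0$ on $S_1$. By \eqref{cartan}, the vector $\dot\psi(t)$ is
characteristic for $S_1$ when $t>0$.

\medskip
{\sc Step II: the characteristic foliation.}
A vector $\sum\xi_iV_i$ is characteristic for $S_1$ if and only if $H\xi=0$,
where the matrix $H$ has the entries $\vt_j(V_i)$ and $d\vt_j(V_i,V_{i'})$.
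These belong to $\RR_U$. Among the minors of $H$ that are not in $\II$,
choose one of largest order and call it $g_2$. By \eqref{ideal}, all larger
minors vanish on $S_1$.

Put $g=g_1g_2$. Then $g\circ\psi$ has finite order at $0$. Decrease $t_0$
again, and let $S\subset S_1$ be the component of $\{f=0,\ g\ne0\}$ that
contains $\psi((0,t_0])$. The rank of $H$ is constant on $S$. After
renumbering the $y_j$, Cramer's rule gives $\RR_U$-linear combinations
$W_1,\dots,W_r$ of the $V_i$ which form a basis of the characteristic vectors
at each point of $S$ and satisfy
\begin{equation}\label{Wy}
W_iy_j=g\,\delta_{ij}\qquad(1\le i,j\le r).
\end{equation}
We have obtained a model.

The characteristic vectors form an involutive distribution on $S$. Indeed, a
characteristic field $W$ satisfies $\mathcal L_W(\vt|_S)=0$, and we can apply
the identity $\iota_{[W,W']}=[\mathcal L_W,\iota_{W'}]$ to $\vt|_S$ and to
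$d\vt|_S$. By Step~I, $\psi((0,t_0])$ lies in one leaf of the resulting
foliation.

\medskip
{\sc Step III: deformation inside the leaf.}
Write $g(\psi(t))=t^ag_0(t)$, where $a\ge0$ and $g_0$ is smooth with
$g_0(0)\ne0$. For $i\le r$, let $T_i$ be the Taylor polynomial of
$y_i\circ\psi$ at $0$ of degree $2a$. Then
$T_i-y_i\circ\psi=t^{2a+1}e_i(t)$ with smooth $e_i$. For $t>0$ consider the
problem
\begin{equation}\label{homot}
\partial_s\Psi=t^{2a+1}\sum_ie_i(t)\frac{W_i(\Psi)}{g(\Psi)},\qquad
\Psi(t,0)=\psi(t).
\end{equation}
Substitute $\Psi=\psi(t)+t^{a+1}\zeta$. Then $g(\Psi)=t^a\tilde g(t,\zeta)$,
where $\tilde g$ is smooth up to $t=0$ and $\tilde g(0,\zeta)=g_0(0)$. The
problem becomes
$$
\partial_s\zeta=\frac1{\tilde g(t,\zeta)}\sum_ie_i(t)\,
W_i\bigl(\psi(t)+t^{a+1}\zeta\bigr),\qquad \zeta(t,0)=0 .
$$
The right-hand side is smooth up to $t=0$, and it is constant when $t=0$. So
for small $t\ge0$ the solution exists for $0\le s\le1$, is smooth in $(t,s)$,
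and satisfies $\tilde g\ne0$.

For $t>0$, all the points $\Psi(t,s)$ lie in $S$, in the leaf that contains
$\psi((0,t_0])$. The curve $z(t)=\Psi(t,1)$ is therefore tangent to this
leaf. It is smooth up to $t=0$, it starts at $\psi(0)$, and $g\circ z$ has
order $a$ at $0$. By \eqref{Wy} and \eqref{homot}, $y_i\circ z=T_i$. Hence
$z$ solves \eqref{arc} with $P_i=T_i'$.

Thus, for small $t_1$, the curve $t\mapsto z(t_1t)$ is a model arc from
$\psi(0)$ to $z(t_1)$. The curve $s\mapsto\Psi(t_1,s)$ is a model arc, with
constant $P_i$, from $\psi(t_1)$ to $z(t_1)$.
\end{proof}

Let $\eta>0$. We call a set $A\subset N\times N$ \emph{$\eta$-thin} if there
is $D\in\N$ with the following property. For every $K$ there is $C$ such
that, for all sufficiently small $\delta>0$, one can find at most
$C\delta^{-\eta}$ maps
$$
(z^-,z^+):I^D\to N\times N,\qquad \|z^\pm\|_{C^K}\le C,
$$
such that every $\alpha\in A$ satisfies
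\begin{equation}\label{thin}
\bigl|\alpha-(z^-,z^+)(\theta)\bigr|\le C\delta,\qquad
\bigl|(z^+)^*\vt-(z^-)^*\vt\bigr|(\theta)\le C\delta
\end{equation}
for one of these maps and some $\theta\in I^D$. The next statement is proved
in the Appendix.

\begin{thm}\label{T-thin}{\sl
For every $\eta>0$, the set $\Gamma$ is a countable union of $\eta$-thin
sets.}
\end{thm}

\subsection{Mappings almost tangent to the distribution}

A bracket-generating family cannot be tangent to a submanifold of positive
codimension. We need a quantitative version of this fact.

\begin{lem}\label{L-br}{\sl
Let $X_1,\dots,X_k$ be smooth fields near a closed ball $B\subset\R^n$ whose
brackets of length at most $s$ span $\R^n$ at each point of $B$. Let
$1\le j<n$, let $v:I^j\to B$ satisfy $\|v\|_{C^3}\le C_0$, and put
$\omega=\partial_1v\wedge\dots\wedge\partial_jv$. If $0<\delta\le1$ and
$$
|\omega\wedge X_i(v)|\le C_0\delta\quad\mbox{on }I^j\qquad(i=1,\dots,k),
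$$
then $|\omega|\le C\delta^{\kappa}$ on $I^j$, where $\kappa=10^{1-s}$ and $C$
depends only on $C_0$, $B$ and the fields.}
\end{lem}

\begin{proof}
Put $\Delta=|\omega|^2=\det(dv^Tdv)$. For a smooth field $X$ define
$$
\xi_X=\operatorname{adj}(dv^Tdv)\,dv^TX(v),\qquad
r_X=\Delta\,X(v)-dv(\xi_X).
$$
These are bounded in $C^2(I^j)$. Where $\Delta\ne0$, the vector $r_X/\Delta$
is the component of $X(v)$ orthogonal to the image of $dv$. Where $\Delta=0$,
we have $r_X=0$. In both cases $|r_X|=|\omega|\,|\omega\wedge X(v)|$.

Suppose that $|\omega\wedge X(v)|$ and $|\omega\wedge Y(v)|$ are at most
$C\sigma$ on $I^j$, where $\sigma\le1$. By Landau's inequality, $dr_X$ and
$dr_Y$ are $O(\sigma^{1/2})$. Differentiate $r_Y$ along $\xi_X$ and $r_X$
along $\xi_Y$, and subtract. The second derivatives of $v$ in the directions
$\xi_X,\xi_Y$ cancel, and we get
$$
\Delta^2[X,Y](v)=dv([\xi_X,\xi_Y])-(\xi_X\Delta)\,Y(v)+(\xi_Y\Delta)\,X(v)
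+O(\sigma^{1/2}).
$$
Taking the exterior product with $\omega$ gives
$|\omega|^4|\omega\wedge[X,Y](v)|\le C\sigma^{1/2}$. Since also
$|\omega\wedge[X,Y](v)|\le C|\omega|$, we obtain
$$
|\omega\wedge[X,Y](v)|\le C\sigma^{1/10}.
$$
By induction, $|\omega\wedge X(v)|\le C\delta^\kappa$ for every bracket $X$
of length at most $s$. As $j<n$, at each point there is a unit vector $e$
orthogonal to the image of $dv$. It is a combination of these brackets with
bounded coefficients, and $|\omega|=|\omega\wedge e|$.
\end{proof}

\subsection{The Sard theorem for analytic distributions}\label{S-T1}

Here we prove Theorem~\ref{T1}. Fix $\ell\in\N$, and fix concentric closed
balls $B\subset B'\subset B''$ of increasing radii in a chart of $M$. Call
$(z_0,\dots,z_\ell)$ a \emph{chain} if
\begin{equation}\label{chain}
(z_{i-1},z_i)\in\Gamma\ \ (1\le i\le\ell),\quad \pi(z_0)=x_0,\quad
h(z_\ell)=0,\quad \pi(z_\ell)\in B .
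\end{equation}
Let $\Sigma$ be the set of the points $\pi(z_\ell)$ for all chains. By
Lemma~\ref{L-red}, countably many such sets cover $E(Z_m\cap\QA)$. So it
suffices to prove that $\dimH\Sigma\le m-1$.

Fix $\eta>0$. By Theorem~\ref{T-thin}, $\Sigma$ is a countable union of sets
$\Sigma'$, each obtained by requiring $(z_{i-1},z_i)\in A_i$ for some
$\eta$-thin sets $A_1,\dots,A_\ell$. Fix one such $\Sigma'$ and an integer
$K\ge3$. Let $\delta$ be small.

\medskip
{\sc Step I: matching the arcs.}
Take products of the maps provided for $A_1,\dots,A_\ell$. We get at most
$C\delta^{-\ell\eta}$ maps
$$
(z_1^-,z_1^+,\dots,z_\ell^-,z_\ell^+):I^D\to N^{2\ell},
$$
bounded in $C^{K+1}$. The number $D$ does not depend on $K$ or $\delta$, and
we may assume $D>n$. For each of these maps let $G$ be the vector with the
components
$$
\pi(z_1^-)-x_0,\qquad z_{i+1}^--z_i^+,\qquad h(z_\ell^+),\qquad
(z_i^+)^*\vt-(z_i^-)^*\vt .
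$$
It is bounded in $C^K$. By \eqref{thin} and \eqref{chain}, for every chain
there are one of these maps and a point $\theta$ such that
$|G(\theta)|\le C\delta$ and $|z_\ell-z_\ell^+(\theta)|\le C\delta$.

Apply Lemma~\ref{L-cut} to $G$, compose with the resulting maps $\phi$, and
keep the notation $z_i^\pm$ for the compositions. We now have at most
$C\delta^{-\ell\eta-D/K}$ maps. For each of them, on the whole cube:
\begin{itemize}
\item the form $(z_1^-)^*\vt$ is $O(\delta^{1/2})$, because
$d(\pi\circ z_1^-)$ is;
\item the forms $(z_i^+)^*\vt$ and $(z_i^-)^*\vt$ differ by $O(\delta)$;
\item the forms $(z_{i+1}^-)^*\vt$ and $(z_i^+)^*\vt$ differ by
$O(\delta^{1/2})$, because the two maps are $O(\delta^{1/2})$-close in $C^1$.
\end{itemize}
Adding these estimates, we obtain
\begin{equation}\label{final}
|(z_\ell^+)^*\vt|\le C\delta^{1/2},\qquad |h(z_\ell^+)|\le C\delta
\qquad\mbox{on }I^D .
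\end{equation}

Put $v=\pi\circ z_\ell^+$. The set $\Sigma'$ lies within $C\delta$ of the
images of the maps $v$. Divide $I^D$ into a bounded number of smaller cubes,
rescale them, and discard those whose images do not come within $C\delta$ of
$B$. After this we may assume that $v(I^D)\subset B'$.

\medskip
{\sc Step II: lowering the rank.}
The map $z_\ell^+$ takes its values in a compact subset of $N$ that does not
depend on $\delta$. So its covectors $p_1,\dots,p_{n-m}$ are uniformly
independent. By \eqref{final}, at every point of $I^D$ the vectors
\begin{equation}\label{list}
\partial_1v,\dots,\partial_Dv,\quad X_1(v),\dots,X_k(v)
\end{equation}
lie within $C\delta^{1/2}$ of the $m$-plane $\bigcap_j\ker p_j$. Hence the
exterior product of any $m+1$ of them is $O(\delta^{1/2})$.

Apply Lemma~\ref{L-br}, with $j=m$, to the restrictions of $v$ to all
$m$-dimensional coordinate slices of $I^D$. It follows that all minors of
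$dv$ of order $m$ are bounded by a constant times a fixed positive power of
$\delta$. Therefore
\begin{equation}\label{sv}
\lambda_m(dv)\le C\delta^{\kappa}\qquad\mbox{on }I^D,
\end{equation}
where $\kappa\in(0,1]$ depends only on $m$, $B''$ and the vector fields. In
particular, $\kappa$ does not depend on $\eta$ or $K$.

\medskip
{\sc Step III: counting.}
Put $\e=\delta^\kappa$ and apply Lemma~\ref{L-ent}, with $j=m-1$, to each
$v$. We find that $\Sigma'$ is covered by at most $C\e^{-\tau}$ balls of
radius $C\e$, where
$$
\tau=m-1+\frac D{K-1}+\frac{\ell\eta+D/K}{\kappa}.
$$
This holds for all small $\e$, so $\dimH\Sigma'\le\tau$. Let $K\to\infty$,
and then take the countable union over $\Sigma'$. This gives
$\dimH\Sigma\le m-1+\ell\eta/\kappa$. Since $\eta$ is arbitrary,
Theorem~\ref{T1} follows.\qed

\subsection{The Sard theorem for Lie groups}

Here we prove Theorem~\ref{T2}. By left translation we may assume that $x_0$
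is the identity. Let $\tilde X_i$ be the right-invariant field that equals
$X_i$ at $x_0$. The fields $\tilde X_i$ are bracket generating, and they
commute with all left-invariant fields. So the functions $p_j(\tilde X_i)$
are constant along every lift \eqref{lift}. They vanish at $t=0$, and hence
also at $t=1$. (This observation is taken from \cite{LMOPV}.)

We may therefore add the functions $p_j(\tilde X_i)$ to $h$ in \eqref{chain}
and in Step~I of Subsection~\ref{S-T1}. Then the vectors $\tilde X_i(v)$ can
be added to the list \eqref{list}, and the product of any $m+1$ vectors of
the longer list is still $O(\delta^{1/2})$.

Restrict $v$ to an $(m-1)$-dimensional coordinate slice, with variable
$\theta'$, and let $\omega$ be the exterior product of its partial
derivatives. Fix $i$ and put
$$
\tilde v(s,\theta')=\exp(s_0sX_i)\cdot v(\theta'),\qquad 0\le s\le1,
$$
where $s_0>0$ is so small that these left translations map $B'$ into $B''$.
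Left translation by $\exp(s_0sX_i)$ carries the vectors
$$
s_0\tilde X_i(v),\ \ \partial_av,\ \ X_{i'}(v)\qquad\mbox{to}\qquad
\partial_s\tilde v,\ \ \partial_a\tilde v,\ \ X_{i'}(\tilde v).
$$
Consequently $\tilde v:I^m\to B''$ satisfies the hypothesis of
Lemma~\ref{L-br} on the whole cube, with $\delta^{1/2}$ in place of $\delta$.
At $s=0$ the conclusion of the lemma reads
$$
|\omega\wedge\tilde X_i(v)|\le C\delta^{\kappa'}
$$
with a fixed $\kappa'>0$. This holds for every $i$. Now apply
Lemma~\ref{L-br} to the slice of $v$ itself, with $j=m-1$ and the fields
$\tilde X_i$. It bounds $|\omega|$ by a constant times a fixed positive power
of $\delta$.

Thus \eqref{sv} holds with $\lambda_{m-1}$ in place of $\lambda_m$ and with a
new $\kappa$, which again does not depend on $\eta$ or $K$. Step~III, with
$j=m-2$, gives $\dimH\Sigma\le m-2$.\qed

\section{Appendix: estimates for model arcs on cubes}

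It remains to prove Theorem~\ref{T-thin}. Exchanging the two factors of
$N\times N$ preserves thinness, so we consider only the pairs $(z(0),z(1))$.

Fix a model and a bound on the degrees of the polynomials $P_i$. Let $c$ be
the vector of their coefficients. For $t>0$ we write \eqref{arc} as
\begin{equation}\label{ode}
\dot z=F(t,z,c),\qquad F=g(z)^{-1}\sum_iP_i(t)W_i(z),
\end{equation}
and we regard a model arc as a pair $(z,c)$. Put $D=\nu+\dim c$. Exhaust $U$
by compact sets $U_1\subset U_2\subset\dots$, each contained in the interior
of the next.

Along a model arc, the matrix $A(t)=\partial_zF(t,z(t),c)$ is a smooth matrix
divided by $g(z(t))^2$, so Lemma~\ref{L-lin} applies to it. Hence for every
model arc there is $b\in\N$ such that
\begin{equation}\label{class}
z([0,1])\subset U_b,\qquad |c|\le b,\qquad |g(z(t))|\ge t^b/b,
\end{equation}
and such that $L=d/dt-A$ has right inverses satisfying \eqref{rinv}. Fix $b$.
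Then choose an integer $J$ with
\begin{equation}\label{J}
J>18b,\qquad 27b(4D+2)/J\le\eta/2 .
\end{equation}
Finally fix $b'\in\N$. Let $\Ar$ be the set of the model arcs that satisfy
\eqref{class} and \eqref{rinv} with this $b$, and for which
$\|z\|_{C^J}\le b'$. Countably many sets $\Ar$ contain all model arcs. So it
suffices to prove that
$$
\{(z(0),z(1)):\ (z,c)\in\Ar\}\quad\mbox{is $\eta$-thin.}
$$
We give $\Ar$ the metric $\sup_{[0,1]}|z-z'|+|c-c'|$. Below, $\e$ is small,
and all constants are uniform over $\Ar$.

\subsection{Cubes of solutions away from the singular point}

\begin{lem}\label{L-cube}{\sl
Let $(z_0,c_0)\in\Ar$. There is a smooth map
$$
I^D\ni\theta\mapsto(z_\theta,c_\theta)\in
C([\e,1],\R^\nu)\times\R^{D-\nu},
$$
whose $C^K$ norm is bounded for every $K$ independently of $\e$ and
$(z_0,c_0)$, such that:
\begin{itemize}
\item[(i)] each $(z_\theta,c_\theta)$ solves \eqref{ode} on $[\e,1]$, and
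$|z_\theta-z_0|\le C\e^{5b}$ there;
\item[(ii)] every arc of $\Ar$ within distance $\e^{9b}$ of $(z_0,c_0)$
coincides on $[\e,1]$ with some $(z_\theta,c_\theta)$.
\end{itemize}}
\end{lem}

\begin{proof}
Let $A$, $L$ and $R$ correspond to $(z_0,c_0)$. We use the supremum norm on
$[\e,1]$. Put
$$
z=z_0+\e^{5b}w,\qquad c=c_0+\e^{9b}a,
$$
where $\|w\|\le\nu+1$ and the coordinates of $a$ lie in $[-1,1]$. By
\eqref{class}, $|g(z(t))|\ge\e^b/(2b)$ on $[\e,1]$. So at these points the
derivatives of $F$ of order $j$ in $(z,c)$ are $O(\e^{-(j+1)b})$. Define
$$
T(w,a)=\e^{-5b}R\bigl[F(\cdot,z,c)-F(\cdot,z_0,c_0)-A(z-z_0)\bigr].
$$
Since $LR$ is the identity, $(z,c)$ solves \eqref{ode} on $[\e,1]$ if and
only if
\begin{equation}\label{fix}
w=\xi+T(w,a)\qquad\mbox{for some }\xi\in\ker L .
\end{equation}

The map $T$ is smooth. At $(0,0)$ we have $T=0$ and $\partial_wT=0$, while
$\partial_aT=O(\e^{-6b+9b-2b})=O(\e^b)$. The derivatives of $T$ of order
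$j\ge2$ are everywhere
$$
O\bigl(\e^{-6b+5bj-(j+1)b}\bigr)=O(\e^b).
$$
Thus every $C^K$ norm of $T$ is $O(\e^b)$.

The normed space $\ker L$ has dimension $\nu$. Choose an Auerbach basis in
it, i.e., a basis of unit vectors whose coordinate functionals have norm one.
Let the coordinates of $\xi$ range over $[-1,1]^\nu$. Then $\|\xi\|\le\nu$,
and every $\xi$ with $\|\xi\|\le1$ occurs. For small $\e$, the contraction
principle gives a unique solution $w$ of \eqref{fix} with $\|w\|\le\nu+1$. By
the implicit function theorem it is smooth in $(\xi,a)$, and its derivatives
of each order are bounded uniformly. Rescaling the cube of the parameters
$(\xi,a)$ to $I^D$ gives the required map and~(i).

For an arc as in (ii), we have $\|w\|\le\e^{4b}$ and $|a|\le1$. So
$\xi=w-T(w,a)$ has norm at most $1$, and (ii) follows from uniqueness.
\end{proof}

\subsection{The number of cubes}

For a function $z$ on $[\e,1]$, let $\hat z$ be the polynomial of degree less
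than $J$ that agrees with $z$ at $\e,2\e,\dots,J\e$. We assume $2J\e<1$. By
scaling,
\begin{equation}\label{int1}
\sup_{[0,2J\e]}|\hat z|\le C\max_{1\le j\le J}|z(j\e)| .
\end{equation}
If $(z,c)\in\Ar$, we can apply this to the difference between $z$ and its
Taylor polynomial at $0$ of degree $J-1$. This gives
\begin{equation}\label{int2}
\sup_{[0,2J\e]}|z-\hat z|\le C\e^J .
\end{equation}

It is essential that the exponent in the next lemma does not depend on $J$.

\begin{lem}\label{L-count}{\sl
For small $\rho$, the set $\Ar$ is the union of at most $C\rho^{-4D-2}$ sets
of diameter at most $\rho$.}
\end{lem}

\begin{proof}
Let $\mathcal N(\rho)$ be the least number of such sets. It is finite by the
Arzel\`a--Ascoli theorem. Write $\rho=\e^{9b}$. By Lemma~\ref{L-cube}, the
arcs in a set of diameter at most $\rho$ belong on $[\e,1]$ to one family
$(z_\theta,c_\theta)$.

Divide $I^D$ into cubes of side at most $\sigma\rho^2$. Two arcs with
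parameters in the same cube differ by at most $C\sigma\rho^2$ on $[\e,1]$,
and so do their vectors $c$. By \eqref{int1} and \eqref{int2}, their distance
in $\Ar$ is at most $C(\sigma\rho^2+\e^J)$. Since $J>18b$, this is at most
$\rho^2$ for a suitable constant $\sigma$ and all small $\rho$. Hence
$$
\mathcal N(\rho^2)\le C\rho^{-2D}\mathcal N(\rho)
\le\rho^{-2D-1}\mathcal N(\rho)\qquad(\rho\le\rho_0).
$$
By induction, $\mathcal N(\rho_i)\le C\rho_i^{-2D-1}$ for
$\rho_i=\rho_0^{2^i}$. If $\rho_{i+1}\le\rho\le\rho_i$, then
$\mathcal N(\rho)\le\mathcal N(\rho_{i+1})\le C\rho^{-4D-2}$.
\end{proof}

\subsection{Passing to the singular point}

Fix $K$. Increasing it, we may assume that $K\ge\max(2,6D/\eta)$.

\medskip
{\sc Step I: the maps.}
By Lemmas~\ref{L-cube} and~\ref{L-count}, all arcs of $\Ar$ belong on
$[\e,1]$ to at most $C\e^{-9b(4D+2)}$ families $(z_\theta,c_\theta)$. For
each family put
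$$
G(\theta)=\Bigl(f(z_\theta(1)),\
\bigl(z_\theta(j\e)-\hat z_\theta(j\e)\bigr)_{1\le j\le2J}\Bigr).
$$
By \eqref{int1}, $G$ is bounded in $C^K$. If $\theta$ is the parameter of an
arc of $\Ar$, then $|G(\theta)|\le C\e^J$ by \eqref{int2}.

Apply Lemma~\ref{L-cut} with $\e^J$ in place of $\delta$. Compose the
families with the resulting maps $\phi$, and keep the notation. All arcs of
$\Ar$ now belong on $[\e,1]$ to at most
\begin{equation}\label{number}
C\e^{-9b(4D+2)-JD/K}
\end{equation}
families of solutions of \eqref{ode}, which are bounded in $C^K$ and satisfy
\begin{equation}\label{dG}
|dG|\le C\e^{J/2}\qquad\mbox{on }I^D .
\end{equation}
For each family define
$$
z^-(\theta)=\hat z_\theta(0),\qquad z^+(\theta)=z_\theta(1).
$$
By Lemma~\ref{L-cube}(i), \eqref{int1} and \eqref{int2}, these maps take
their values in $U_{b+1}$ when $\e$ is small. They are bounded in $C^K$.

Let $(z,c)\in\Ar$, and let $\theta$ be its parameter in one of the families.
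Then $z^+(\theta)=z(1)$ and $|z^-(\theta)-z(0)|\le C\e^J$. It remains to
compare the pullbacks of $\vt$ at this point $\theta$. Let $w(t)$ and $c'$ be
the derivatives of $z_\theta(t)$ and $c_\theta$ at $\theta$ in a unit
direction. They are bounded, and the corresponding derivative of
$\hat z_\theta$ is $\hat w$.

\medskip
{\sc Step II: the interval $[\e,1]$.}
We have $\dot w=\partial_zF\,w+\partial_cF\,c'$, and therefore
\begin{equation}\label{var}
\frac d{dt}\,\vt_{z(t)}(w(t))=(\mathcal L_F\vt)(w)+\vt(\partial_cF\,c').
\end{equation}
Here the Lie derivative is taken with $t$ and $c$ fixed. The last term is
zero, because $z(t)\in S$ and $\partial_cF\,c'$ is a combination of the
$W_i$. The field $F$ is characteristic for $S$, so $\mathcal L_F\vt$ vanishes
on $T_{z(t)}S=\ker df$. By \eqref{class}, its norm at $z(t)$ is at most
$C\e^{-2b}$.

By property~(b) of a model, some $l\times l$ minor of $df$ at $z(t)$ is at
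least $\e^b/C$ in modulus. So $w(t)$ lies within $C\e^{-b}|df(w(t))|$ of
$T_{z(t)}S$. Again by~(b), $f$ is constant along every solution of
\eqref{ode}. Hence $df(w(t))=df(w(1))$, and this is $O(\e^{J/2})$ by
\eqref{dG}. Integrating \eqref{var}, we obtain
\begin{equation}\label{cons}
\bigl|\vt_{z(t)}(w(t))-\vt_{z(1)}(w(1))\bigr|\le C\e^{J/2-3b}
\qquad(\e\le t\le1).
\end{equation}

\medskip
{\sc Step III: extrapolation to $t=0$.}
In the coordinates of $U$, the forms $\vt_j=p_j\,dx$ have linear
coefficients. So
$$
\Pi(t)=\vt_{\hat z(t)}(\hat w(t))-\vt_{z(1)}(w(1))
$$
is a vector polynomial of degree at most $2J-2$. At the points
$\e,2\e,\dots,2J\e$ we have $|z-\hat z|\le C\e^J$ by \eqref{int2}, and
$|w-\hat w|\le C\e^{J/2}$ by \eqref{dG}. With \eqref{cons}, this shows that
$|\Pi|\le C\e^{J/2-3b}$ at these $2J$ points. Lagrange's interpolation
formula, whose weights at $t=0$ do not depend on $\e$, and the inequality
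$J>18b$ give
$$
|\Pi(0)|\le C\e^{J/2-3b}\le C\e^{J/3}.
$$
But $\Pi(0)$ is the value of $(z^-)^*\vt-(z^+)^*\vt$ at $\theta$ on the
chosen unit vector.

Thus \eqref{thin} holds with $\delta=\e^{J/3}$. By \eqref{J} and the choice
of $K$, the number \eqref{number} equals
$$
C\delta^{-27b(4D+2)/J-3D/K}\le C\delta^{-\eta}.
$$
This proves Theorem~\ref{T-thin}, and with it Theorems~\ref{T1}
and~\ref{T2}.\qed

\end{document}
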